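# Conformal Boundary Conditions of the Compact Boson and Defect Lines of the Ising Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** The conformal boundary conditions of a free boson on a circle are conjectured to be given by a list due to Friedan, and the conformal defect lines of the critical Ising model by a list due to Oshikawa and Affleck. We prove both conjectures in the setting of algebraic boundary conformal field theory. The radius is arbitrary, only the stress tensor is required to be reflected, and nothing is assumed about discreteness of the spectrum. The proof extends the bulk charges, by braided induction, to an $SU(2)$ loop group net which appears on the boundary. We also classify the topological interfaces between any two compact bosons. The Friedan–Janik boundary conditions at irrational radius are shown to exist, with a unique vacuum and a dense point spectrum.

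## §1. Introduction

A two-dimensional conformal field theory (CFT) can end on a boundary in many ways, since conformal invariance only requires the stress tensor to be reflected. Boundaries which reflect a rational chiral algebra are well understood (cf. [LR2]). For $c\geq1$ the Virasoro algebra is not rational, and it becomes difficult to show that a list of boundary conditions is complete.

The basic example is the boson on a circle of radius $R$, normalized so that $R=1$ is self-dual. At $R=1$ there is a family of boundary conditions parametrized by $SU(2)$ (cf. [CKLM], [RS]). Friedan [Fr] proposed a complete list for every $R$. The corresponding boundary states were constructed in [Ja] and [GR], and arguments for completeness based on sewing relations are given in [GRW] and [GR]. At irrational $R$ the list contains an interval of states whose status has been questioned (cf. [CRS]). By folding, a defect line in the Ising model is a boundary condition for the $\mathbb Z_2$ orbifold at $R=\sqrt2$, and Oshikawa and Affleck [OA] used this to propose a list of all such lines (also cf. [QRW]).

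The closest recent work is that of Choi, Lam and Rayhaun [CLR]. They argue that the known boundaries and topological lines are complete at $R=1$, relate their criterion to results on conformal nets, and deduce a classification for the non-compact boson. Rational radii are related to $R=1$ by gauging finite groups, but irrational radii, including that of the Ising model, are not. To our knowledge completeness has not been proved for them.

Our method has a parallel in Xu's work on cosets [X1]. There the sectors of a net which is hard to study directly are extended to a loop group net by braided induction ([LR1], [X2], also cf. [BE]), and multiplicities are computed in the larger net. Boundaries are not considered in [X1], and in our problem no larger net is given in advance. We show that the boundary produces one: unless the left and right currents agree up to sign, they generate the level 1 net of $LSU(2)$. A bulk field acts on this net by inducing its left charge along one current and its right charge along the other, with opposite braidings. It can have a nonzero expectation value only if the two induced automorphisms cancel.

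The paper is organized as follows. In §2 we recall the chiral nets that we need, define boundary conditions following Longo and Rehren, and state the two conjectures. In §3 we prove a general classification, Th. 3.6, for lattice theories with boundaries reflecting $r$ copies of the $c=1$ Virasoro net. The two main steps are Lemma 3.1 and Prop. 3.4. In §4 we deduce Friedan's conjecture (Th. 4.1), classify the boundary conditions of the $\mathbb Z_2$ orbifolds (Th. 4.3), and list all Ising defect lines (Th. 4.4). Topological interfaces are treated in 4.4.

Three limits on the scope should be noted. Completeness refers to the definition in 2.2, which requires a vacuum vector. For orbifolds other than the Ising case we classify boundary conditions up to the $\mathbb Z_2$ symmetry of the orbifold. The three exceptional theories with $c=1$ (cf. [Gi], [EL]) are not treated.

## §2. Boundary CFT in the algebraic setting

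### 2.1 The chiral nets

We write $S^1=\mathbb R\cup\{\infty\}$. An *interval* is a bounded open interval of $\mathbb R$, unless it is called an interval of $S^1$. The notation $K_1<K_2$ means that the closure of $K_1$ lies to the left of the closure of $K_2$. Hilbert spaces are separable and representations are locally normal.

Let $\mathcal F$ be the conformal net of the level 1 vacuum representation of $LSU(2)$ (cf. [FG], [PS]). It has the split property. A *path* is a smooth map $\gamma:\mathbb R\to SU(2)$ which is constant near $-\infty$ and near $+\infty$. A *loop* is a path equal to $1$ near both ends. Loops act by a continuous projective unitary representation, and those supported in $K$ generate $\mathcal F(K)$.

For a path $\gamma$, conjugation by any loop which agrees with $\gamma$ on $K$ defines an automorphism $\alpha_\gamma$ of $\mathcal F(K)$. These automorphisms are compatible with inclusions and multiplicative in $\gamma$. Constant paths give an action of $SO(3)$, whose fixed point net is the Virasoro net $\mathrm{Vir}$ with $c=1$ (cf. [Re]).

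For a unit vector $\nu\in\mathbb R^3$ let $\sigma_\nu$ be the corresponding Pauli matrix, and let $W_\nu(h)$ be the Weyl operator of the loop $\exp(2\pi ih\sigma_\nu)$. These operators generate the fixed point net $\mathcal U_\nu$ of the rotations about $\nu$. It is a copy of the $U(1)$ current net $\mathcal U$, whose Weyl operators we denote by $W(h)$.

If $f'$ has compact support, the path $\exp(2\pi if\sigma_\nu)$ induces an automorphism $\alpha_f$ of $\mathcal U$. With the appropriate sign convention it multiplies $W(h)$ by $\exp(4\pi i\int f'h)$. It defines the Fock representation of charge $p=f(+\infty)-f(-\infty)$, with character $q^{p^2}/\eta$ (cf. [BMT]). The vacuum space of $\mathcal F$ is the sum of the Fock spaces of integer charge.

We will use the following known results.

**(V1)** $\mathrm{Vir}$ is strongly additive ([X3]). Every representation of $\mathrm{Vir}^{\otimes r}$ on $S^1$ carries a positive energy representation $U$ of the universal cover of the Möbius group. Each $U(g)$ is a product of local operators implementing diffeomorphisms ([DFK], [We]).

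**(V2)** For every interval $K$ and integer $j\geq0$, the algebra $\mathcal F(K)$ contains a spin $j$ multiplet of isometries $\psi_{j,a}$, $|a|\le j$, whose ranges are orthogonal and sum to $1$. The formula $\rho_j(t)=\sum_a\psi_{j,a}t\psi_{j,a}^*$ defines the sector of $\mathrm{Vir}$ with lowest weight $j^2$, and these sectors compose like the representations of $SO(3)$. Put $\psi_j=\psi_{j,0}$. For every interval $K_1\supset K$, the sum $\sum_j\psi_j^*\mathrm{Vir}(K_1)$ is a weakly dense $*$-subalgebra of $\mathcal U(K_1)$ ([DR], [Re]).

**(V3)** Suppose that a conformal net has Virasoro subnet $\mathrm{Vir}$, and that its vacuum space is a direct sum of sectors $\rho_j$. Then it is isomorphic to $\mathcal F^H$ for a closed subgroup $H\subset SO(3)$ ([C2], also [X3]). Every conformal subnet of $\mathcal F$ containing $\mathrm{Vir}$ is such a fixed point net ([C1]). In particular, an embedding of $\mathcal U$ in $\mathcal F$ which is the identity on $\mathrm{Vir}$ has the form $W(h)\mapsto W_\nu(h)$.

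For $x\in[-1,1]$ fix unit vectors $\nu,\nu'$ with $\nu\cdot\nu'=x$, and put $N_x=\mathcal U_\nu\vee\mathcal U_{\nu'}$. By (V3), $N_x=\mathcal F$ if $|x|<1$, while $N_{\pm1}=\mathcal U_\nu$. Define
$$
\Gamma_{\pm1}=\{(p,\bar p):p=\pm\bar p\},\qquad 
\Gamma_x=\{(p,\bar p):p+\bar p\in\mathbb Z,\ p-\bar p\in\mathbb Z\}\quad(|x|<1),
$$
and
$$
\mathrm{ch}_{\pm1}(p,\bar p)=\frac{q^{(p\mp\bar p)^2}}{\eta},\qquad
\mathrm{ch}_x(p,\bar p)=\sum_{n\in\mathbb Z}\frac{q^{(n+\delta)^2}}{\eta}\quad(|x|<1),
$$
where
$$
\cos2\pi\delta=\cos2\pi p\,\cos2\pi\bar p+x\sin2\pi p\,\sin2\pi\bar p. \tag{2.1}
$$

Let $J<I$ be intervals. We call smooth functions $f,g$ *step functions of charge $(p,\bar p)$ on $I\times J$* if $f'$ and $g'$ have compact supports in $I$ and $J$ respectively, and
$$
f(-\infty)=0,\quad f(+\infty)=p,\qquad g(-\infty)=\bar p,\quad g(+\infty)=0 .
$$
We associate with them the path
$$
\gamma=\exp(2\pi if\sigma_\nu)\exp(2\pi ig\sigma_{\nu'}). \tag{2.2}
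$$
The two factors are the braided inductions of $\alpha_f$ from $\mathcal U_\nu$ and of $\alpha_g$ from $\mathcal U_{\nu'}$, taken with opposite braidings. Note that $\alpha_\gamma$ preserves $N_x$.

**Lemma 2.1.** *The representation $t\mapsto\alpha_\gamma^{-1}(t)$ of $\mathrm{Vir}$ on the vacuum space of $N_x$ has character $\mathrm{ch}_x(p,\bar p)$. If $(p,\bar p)\notin\Gamma_x$, it has no nonzero Möbius invariant vector. If $(p,\bar p)\in\Gamma_x$, then $\alpha_\gamma$ is implemented on $N_x$ by a unitary localized in the convex hull of $I\cup J$.*

*Proof.* For $x=\pm1$ the automorphism is $\alpha_{f\pm g}$, of charge $p\mp\bar p$. When this charge vanishes, $W_\nu(f\pm g-p)$ implements it.

Let $|x|<1$. Multiplying $\gamma$ by constants or by a loop does not change the class of the representation of $\mathrm{Vir}$. So we may replace $\gamma$ by $\exp(2\pi if_1\sigma_\nu)$, where $f_1$ goes from $0$ to $\delta$ and $e^{\pm2\pi i\delta}$ are the eigenvalues of $\gamma(-\infty)^{-1}\gamma(+\infty)$. This gives the character, and taking the trace gives (2.1).

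There is an invariant vector exactly when $\gamma(-\infty)=\gamma(+\infty)$. The tori of $\nu$ and $\nu'$ meet only in $\pm1$, so this means $(p,\bar p)\in\Gamma_x$. In that case one of $\pm\gamma$ is a loop supported in the hull, and $\alpha_{-\gamma}=\alpha_\gamma$. ∎

### 2.2 Boundary conditions

We use two-dimensional conformal nets as in [KL]. A double cone is a product $O=I\times J$ of intervals in the light-cone coordinates. The double cones of the half plane form the set
$$
\mathcal O=\{I\times J:J<I\}.
$$
The *hull* $\hat O$ is the convex hull of $I\cup J$. We say that $O$ *surrounds* $K$ if $J<K<I$.

Two spacelike separated members of $\mathcal O$ lie in a common member. Any two members with hull in $K$ are joined by a chain of such members in which consecutive terms are comparable under inclusion.

Put $\mathcal V=\mathrm{Vir}^{\otimes r}$. Let $B$ be a two-dimensional conformal net containing a left and a right copy of $\mathcal V$ which generate its conformal symmetry. We write $t_L,t_R$ for the two copies of $t$. The following definition is that of [LR2], with the bulk net fixed in advance.

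**Definition.** A *boundary representation* of $B$ is a family $\pi$ of normal representations of the algebras $B(O)$, $O\in\mathcal O$, on one Hilbert space, compatible with inclusions, such that
$$
\pi(t_L)=\pi(t_R)\qquad\text{for all }t\in\mathcal V(K)\text{ and all intervals }K,
$$
and such that this representation of $\mathcal V$ on $\mathbb R$ extends to a representation $\pi_\partial$ on $S^1$.

It is a *boundary condition* if the $U$-invariant vectors are the multiples of one cyclic unit vector $\Omega$. The set of unitary equivalence classes of boundary conditions is denoted by $\mathrm{Bd}(B)$.

For $r=1$ only the stress tensor is required to be reflected. By (V1), an operator which intertwines two representations of $\mathcal V$ on $\mathbb R$ also intertwines their extensions to $S^1$. We will use this without comment.

We write $\omega$ for the state of $\Omega$. A *monomial* is a product $\pi(b_1)\cdots\pi(b_n)$ with $b_i\in B(O_i)$. Let $M(K)$ be the von Neumann algebra generated by the $\pi(B(O))$ with $\hat O\subset K$. By locality, $M(K)$ commutes with $\pi(B(O))$ whenever $O$ surrounds $K$. The spectrum is called *compact* if $L_0$ has finite-dimensional spectral subspaces on bounded sets.

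**Lemma 2.2.** *(1) In a boundary representation, $\pi(B(O))$ commutes with $\pi_\partial(\mathcal V(K'))$, where $K'$ is the complementary interval of $\hat O$ in $S^1$. Moreover, $U$ implements the translations and dilations which preserve the half plane.*

*(2) A boundary condition is irreducible. If $b$ is a monomial and $b_s$ is its dilation by the factor $s$ about a point $a\in\mathbb R$, then $b_s\to\omega(b)1$ weakly as $s\to0$.*

*Proof.* Ad (1): If $t$ is localized to the right of $\hat O$, then $t_L$ lies in a member of $\mathcal O$ spacelike to $O$. If $t$ is localized to the left, the same holds for $t_R$. The first statement follows by strong additivity.

Let $g$ be a Möbius transformation near the identity, and let $O=I\times J$. Write $g=\varphi_1\varphi_2\varphi_3$, where $\varphi_1$ and $\varphi_2$ are supported near $I$ and near $J$, and $\varphi_3$ is the identity near $I\cup J$. The operator implementing $\varphi_3$ commutes with $\pi(B(O))$. The other two are the images under $\pi$ of the bulk operators which implement $\varphi_1$ on the left coordinate and $\varphi_2$ on the right coordinate. Hence $U(g)$ acts geometrically.

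Ad (2): An operator commuting with $\pi$ commutes with $U$. It therefore preserves $\mathbb C\Omega$, and is a scalar.

Let $\mathfrak C$ be the $*$-algebra generated by the $\pi(B(I\times J))$ with $\sup J<a<\inf I$. Suppose $\xi\perp\mathfrak C\Omega$. Translate the factors of a monomial independently, apply the result to $\Omega$, and pair with $\xi$. The function so obtained vanishes on a nonempty open set of translation parameters. By positivity of the energy it is the boundary value of a function holomorphic in a tube, so it vanishes identically. Thus $\mathfrak C\Omega$ is dense.

Each $c\in\mathfrak C$ commutes with $b_s$ for small $s$. The dilations converge weakly to the projection onto the $U$-invariant vectors. Hence $b_sc\Omega=cb_s\Omega\to\omega(b)c\Omega$ weakly. ∎

Next we recall the lattice nets (cf. [AGT]). Let $\Lambda\subset\mathbb R^r\times\mathbb R^r$ be a discrete subgroup on which $|p|^2-|\bar p|^2$ takes integer values. The net $B_\Lambda$ has the following properties.

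**(B1)** It contains a left and a right copy of $\mathcal U^{\otimes r}$. They generate the tensor product subnet $B_0$, which contains the stress tensor.

**(B2)** Given $\mathbb R^r$-valued step functions $f,g$ on $O$ of charge $\lambda\in\Lambda$, there is a unitary $V\in B_\Lambda(O)$ which implements $\alpha_f$ on the left copy and $\alpha_g$ on the right copy. We call $V$ a *unitary of charge $\lambda$*. Charges add under products. Two unitaries of the same charge in $B_\Lambda(O)$ differ by an element of $B_0(O)$.

**(B3)** For any choice of such unitaries $V_\lambda$, the sum $\sum_\lambda V_\lambda B_0(O)$ is a weakly dense $*$-subalgebra of $B_\Lambda(O)$. Each character $\chi$ of $\Lambda$ defines an automorphism $a_\chi$ which fixes $B_0$ and multiplies $V_\lambda$ by $\chi(\lambda)$. Averaging over $\chi$ gives a faithful normal conditional expectation $E$ onto $B_0(O)$.

### 2.3 Two conjectures

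The compact boson $B_R$ is the lattice net of
$$
\Lambda_R=\{(p,\bar p):p+\bar p\in R\mathbb Z,\ \ p-\bar p\in R^{-1}\mathbb Z\}.
$$
The *Dirichlet* and *Neumann* conditions are those which identify the left and right currents up to sign.

**Conjecture 1** (Friedan). *The set $\mathrm{Bd}(B_R)$ consists of a circle of Dirichlet conditions, a circle of Neumann conditions, and one further family. If $R=a/b$ in lowest terms, this family is the quotient by $\mathbb Z_a\times\mathbb Z_b$ of the set of matrices in $SU(2)$ with no zero entry. If $R$ is irrational, it is an open interval.*

Let $\mathcal I$ be the two-dimensional Ising net. It has the three Cardy boundary conditions $+$, $-$ and free (cf. [LR2], [LR3]). A *defect line* of the Ising model is a boundary condition of the folded net $\mathcal I\otimes\mathcal I$, with $r=1$ and $\mathcal V$ generated by the total stress tensor.

**Conjecture 2** (Oshikawa–Affleck). *A defect line of the Ising model with compact spectrum either belongs to one of two open intervals, obtained from the Dirichlet and Neumann conditions of $B_{\sqrt2}$, or is one of the eight products of two Cardy conditions which are not both free.*

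## §3. Braided induction on the boundary

### 3.1 The net generated by the currents

Let $\pi$ be a boundary representation of $B_\Lambda$. Denote by $U^L(K)$ and $U^R(K)$ the images of the left and right copies of $\mathcal U^{\otimes r}(K)$, and put
$$
N(K)=U^L(K)\vee U^R(K).
$$
Let $N_i(K)$ be defined in the same way using only the $i$-th tensor factor. Both $U^L(K)$ and $U^R(K)$ contain $\pi_\partial(\mathcal V(K))$. By (V2),
$$
N(K)=\pi_\partial(\mathcal V(K))\vee N(G)\qquad\text{for every interval }G\subset K, \tag{3.1}
$$
and similarly for $N_i$.

**Lemma 3.1.** *The algebras $N(K_1)$ and $N(K_2)$ commute if $K_1<K_2$. The algebras $N_i(K)$ and $N_k(K)$ commute if $i\neq k$.*

*Proof.* Each of the nets $U^L$ and $U^R$ is local. The algebras $U^L(K_2)$ and $U^R(K_1)$ commute because both come from $B_0(K_2\times K_1)$. It remains to show that $U^R(K_2)$ commutes with $U^L(K_1)$.

The algebra $U^R(K_2)$ is generated by $\pi_\partial(\mathcal V(K_2))\subset U^L(K_2)$ and the operators $\pi((\psi_j)_R)$, with $\psi_j$ localized in $K_2$ in one tensor factor. Choose $K_0<K_1$ and a second multiplet $\psi'_{j,a}\in\mathcal F(K_0)$. The unitary
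$$
u=\sum_a\psi'_{j,a}\psi_{j,a}^*
$$
is $SO(3)$-invariant, so it belongs to $\mathrm{Vir}$. It commutes with $\mathcal F(K_1)$, and $u\psi_j=\psi_j'$. Since $\pi(u_R)=\pi(u_L)$, we have
$$
\pi((\psi_j)_R)=\pi(u_L)^*\,\pi((\psi'_j)_R).
$$
The first factor commutes with $U^L(K_1)$. The second lies in $U^R(K_0)$, so it also commutes with $U^L(K_1)$.

For the last statement, note that $N_i(K)$ commutes with the $k$-th Virasoro factor, and conversely. Now apply (3.1) to $N_i$ and $N_k$ with subintervals $G_1<G_2$. ∎

**Lemma 3.2.** *Let $V\in B_\Lambda(O)$ be a charged unitary with step functions $f,g$. Let $O$ surround $G$, let $K\supset\hat O$, and put $K_+=(\inf G,\sup K)$ and $K_-=(\inf K,\sup G)$.*

*(1) The algebras $N(G)$, $U^L(K_+)$ and $U^R(K_-)$ generate $N(K)$, and $\mathrm{Ad}\,\pi(V)$ acts on them by $\mathrm{id}$, $\alpha_f$ and $\alpha_g$ respectively. In particular, $\pi(V)$ normalizes $N(K)$.*

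*(2) If $V'\in B_\Lambda(O')$ has the same charge, then $\pi(V')=\pi(b_1)\cdots\pi(b_n)\pi(V)$, with elements $b_i\in B_0(O_i)$ which do not depend on $\pi$.*

*Proof.* Ad (1): By (3.1), $N(K_+)=N(G)\vee U^L(K_+)$ and $N(K_-)=N(G)\vee U^R(K_-)$. These two algebras generate $N(K)$ because $K_+$ and $K_-$ overlap. If $O=I\times J$, then $K_+\times J$ and $I\times K_-$ belong to $\mathcal O$ and contain $O$. So the bulk relations (B2) are preserved by $\pi$ on $U^L(K_+)$ and $U^R(K_-)$. Both $f$ and $g$ vanish on $G$.

Ad (2): Join $O$ to $O'$ by a chain and use (B2) at each step. ∎

For $x\in[-1,1]^r$ put
$$
N_x=N_{x_1}\otimes\dots\otimes N_{x_r},\qquad 
\Lambda_x=\{(p,\bar p)\in\Lambda:(p_i,\bar p_i)\in\Gamma_{x_i}\text{ for all }i\}.
$$
We say that $\pi$ has *type $x$* if there are compatible isomorphisms $N(K)\simeq N_x(K)$ which, in each factor, send $\pi(W(h)_L)$ to $W_\nu(h)$ and $\pi(W(h)_R)$ to $W_{\nu'}(h)$. The isomorphisms and the type are unique when they exist, and we use them as identifications.

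**Proposition 3.3.** *Every boundary condition of $B_\Lambda$ has a type $x$. The closure $H_N$ of $\bigcup_KN(K)\Omega$ carries the vacuum representation of $N_x$.*

*Proof.* By (V2), the algebra $N(K)$ is the weak closure of the span of products
$$
\Psi_1^*\cdots\Psi_n^*\,\pi_\partial(t),\qquad t\in\mathcal V(K),
$$
where each $\Psi_m$ is the image of a left or right copy of some $\psi_j$. On the closure of $\pi_\partial(\mathcal V)\Omega$, the operator $\Psi_1^*\cdots\Psi_n^*$ intertwines a product of sectors $\rho_j$ with $\pi_\partial$. Hence $H_N$ is a direct sum of tensor products of sectors $\rho_j$. In particular $e^{2\pi iL_0}=1$ on $H_N$.

Local diffeomorphisms act geometrically on $U^L$ and $U^R$, since they are implemented inside $\mathcal U^{\otimes r}$. By (V1), so do Möbius transformations near the identity. Together with Lemma 3.1, this shows that the restriction of $N$ to $H_N$ extends to a conformal net on $S^1$, with unique vacuum $\Omega$.

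Its commuting subnets $N_i$ generate it, so it is their tensor product, by Takesaki's theorem on conditional expectations. Each $N_i$ satisfies the hypothesis of (V3), and therefore embeds in $\mathcal F$. By the last part of (V3), its two copies of $\mathcal U$ are given by unit vectors $\nu$ and $\nu'$. So the restriction of $N$ to $H_N$ is $N_x$ for some $x$.

It remains to see that restriction to $H_N$ is faithful on $N(K)$. Choose $O$ surrounding $K$ and charged unitaries $V_\lambda\in B_\Lambda(O)$. By Lemma 3.2, the closed span of the spaces $\pi(V_\lambda)H_N$ is invariant under $\pi$. It is thus the whole Hilbert space. Since $\pi(V_\lambda)$ commutes with $N(K)$, an element of $N(K)$ which vanishes on $H_N$ is zero. ∎

**Proposition 3.4.** *Let $\pi$ be a boundary representation of type $x$. Let $V\in B_\Lambda(O)$ have charge $\lambda=(p,\bar p)$, and let $\gamma$ be the $r$-tuple of paths (2.2) given by its step functions.*

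*(1) $\mathrm{Ad}\,\pi(V)=\alpha_\gamma$ on every $N(K)$.*

*(2) If $\lambda\in\Lambda_x$ and $u\in N(\hat O)$ implements $\alpha_\gamma$, then $z=u^*\pi(V)$ commutes with every $\pi(B_\Lambda(O'))$.*

*(3) Let $H_0$ be a subspace carrying the vacuum representation of $N_x$. Then $\pi(V)H_0$ is a subrepresentation of $\pi_\partial$ with character $\prod_i\mathrm{ch}_{x_i}(p_i,\bar p_i)$. It has a nonzero $U$-invariant vector only if $\lambda\in\Lambda_x$.*

*Proof.* Ad (1): We may enlarge $K$ so that it contains $\hat O$. The two automorphisms agree on the three generating algebras of Lemma 3.2(1).

Ad (2): The unitary $u$ exists by Lemma 2.1. By (1), $z$ commutes with all $N(K)$. If $z'$ is obtained from another unitary of charge $\lambda$, then $z'z^*$ lies in some $N(K)$ by Lemma 3.2(2), and commutes with it. So $z'$ is a scalar multiple of $z$.

Given $O'$, we may therefore assume that $O'$ surrounds $\hat O$. Then both $u$ and $\pi(V)$ commute with $\pi(B_\Lambda(O'))$.

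Ad (3): We have $\pi_\partial(t)\pi(V)\xi=\pi(V)\alpha_\gamma^{-1}(t)\xi$ for $\xi\in H_0$. Apply Lemma 2.1 in each factor. ∎

### 3.2 The classification

To prove existence we need to induce boundary representations. Let $B$ be graded by a countable abelian group, with the grading given by an action of the dual group. Assume that the degree zero subnet $B^0$ contains both copies of $\mathcal V$, and that each $B(O)$ contains a unitary $V_\lambda$ of every degree $\lambda$. Let $E$ be the expectation onto $B^0$.

**Lemma 3.5.** *A boundary representation $\pi^0$ of $B^0$ on $H^0$ induces a boundary representation $\Pi$ of $B$ on $\bigoplus_\lambda V_\lambda\otimes H^0$. The decomposition is independent of the choice of the $V_\lambda$, and the summand of degree zero carries $\pi^0$. If the $V_\lambda$ are localized in $O$, then an element $b$ of $B^0$ localized spacelike to $O$ acts as $1\otimes\pi^0(b)$.*

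*Proof.* For $O\in\mathcal O$ let $H_O$ be the separated completion of $B(O)\otimes H^0$ for the inner product
$$
\langle b\otimes\xi,b'\otimes\xi'\rangle=\langle\xi,\pi^0(E(b^*b'))\xi'\rangle .
$$
It carries a normal representation of $B(O)$, and $H_O=\bigoplus_\lambda V_\lambda\otimes H^0$.

For $O\subset O'$ the natural map $H_O\to H_{O'}$ is unitary, because the same $V_\lambda$ can be used for both. The poset $\mathcal O$ is a basis of convex open subsets of a half plane, so it is connected and simply connected (cf. [Ru]). Hence these unitaries identify all the spaces $H_O$ consistently. This defines $\Pi$. The last assertion of the lemma follows from locality.

Let $t\in\mathcal V(K)$ and let $O$ surround $K$. Both $t_L$ and $t_R$ act on $H_O$ as $1\otimes\pi^0_\partial(t)$, so $\Pi(t_L)=\Pi(t_R)$.

Now let $K'$ be an interval of $S^1$ containing $\infty$, and choose $O$ with hull disjoint from $K'$. For $t\in\mathcal V(K')$ define $\Pi_\partial(t)=1\otimes\pi^0_\partial(t)$ on $H_O$. This is well defined by Lemma 2.2(1). It is independent of $O$, since the admissible $O$ are joined by chains. On a bounded subinterval of $K'$ it agrees with $\Pi(t_L)$ or $\Pi(t_R)$, according as the subinterval lies to the right or to the left of $\hat O$. This is the required extension to $S^1$. ∎

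**Theorem 3.6.** *Let $B_\Lambda$ be a lattice net.*

*(1) Every boundary condition has a type $x\in[-1,1]^r$, and every type occurs.*

*(2) The boundary conditions of type $x$ form a single orbit under $\pi\mapsto\pi\circ a_\chi$. Moreover, $\pi\circ a_\chi\simeq\pi$ if and only if $\chi$ is trivial on $\Lambda_x$.*

*(3) The Hilbert space of a boundary condition of type $x$ is*
$$
\bigoplus_{\lambda\in\Lambda/\Lambda_x}\pi(V_\lambda)H_N,
$$
*and the summand of $\lambda=(p,\bar p)$ has character $\prod_i\mathrm{ch}_{x_i}(p_i,\bar p_i)$.*

*Proof.* Let $\pi$ be a boundary condition. It has a type $x$ by Prop. 3.3. Fix charged unitaries $V_\lambda$ in one double cone. By Prop. 3.4, Lemma 2.2(2) and the uniqueness of the vacuum,
$$
\Omega\perp\pi(V_\lambda)H_N\quad(\lambda\notin\Lambda_x),\qquad
\pi(V_\lambda)=c_\lambda u_\lambda\quad(\lambda\in\Lambda_x). \tag{3.2}
$$
Here $c_\lambda$ is a phase, and the unitaries $u_\lambda\in N_x$ can be chosen independently of $\pi$.

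Ad (3): The spaces $\pi(V_\lambda)H_N$ span the Hilbert space, as in the proof of Prop. 3.3. By (3.2) and Lemma 3.2, two of them are equal if $\lambda-\mu\in\Lambda_x$, and orthogonal otherwise. The characters are given by Prop. 3.4(3).

Ad (2): The operators $\pi(V_\lambda)n$, with $n\in\bigcup_KN(K)$, span a $*$-algebra. By (B2) and Prop. 3.4(1), its multiplication rules depend only on $x$. By (3.2), the vacuum state on it depends only on $x$ and the phases $c_\lambda$. By Lemma 3.2(2), every charged unitary in every double cone is represented by an element of this algebra, through a formula independent of $\pi$. The GNS construction and local normality now show that $x$ and $(c_\lambda)$ determine $\pi$ up to unitary equivalence. Conversely, they are invariants of $\pi$.

Let $\pi'$ have the same type, with phases $c'_\lambda$. The element $V_\lambda V_\mu V_{\lambda+\mu}^*$ lies in $B_0$ and has the same image in $N_x$ under $\pi$ and $\pi'$. So $\lambda\mapsto c'_\lambda/c_\lambda$ is a character of $\Lambda_x$, and it extends to a character of $\Lambda$. Since composing with $a_\chi$ multiplies $c_\lambda$ by $\chi(\lambda)$, (2) follows.

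Ad (1): It remains to construct a boundary condition of a given type $x$. On the vacuum space $H^0$ of $N_x$ put
$$
\pi^0(W(h)_L)=W_\nu(h),\qquad\pi^0(W(h)_R)=W_{\nu'}(h)
$$
in each factor. By the split property this is normal on each $B_0(O)$, $O\in\mathcal O$. So it is a boundary representation of $B_0$. Let $\Pi$ be the induced representation of $B_\Lambda$, and put $H_\lambda=V_\lambda\otimes H^0$. Taking $O$ to surround $K$ in Lemma 3.5 shows that $\Pi$ has type $x$.

Apply Prop. 3.4(2) to a basis of $\Lambda_x$. This gives a unitary representation $\mu\mapsto z_\mu$ of $\Lambda_x$ which commutes with $\Pi$ and satisfies $z_\mu H_\lambda=H_{\lambda+\mu}$. Let $H^1$ be the sum of the $H_\lambda$ over a set of representatives of $\Lambda/\Lambda_x$ containing $0$.

An operator of definite charge maps each of these summands to $z_\mu$ times another one. Replacing every $z_\mu$ by $1$ therefore gives compatible $*$-representations $\pi$ on $H^1$ of the algebras $\sum_\lambda V_\lambda B_0(O)$. On $B_0$, the representation $\pi$ is the restriction of $\Pi$ to $H^1$, and we take $\pi_\partial$ to be the restriction of $\Pi_\partial$.

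We check that $\pi$ extends normally to $B_\Lambda(O)$, where $O=I\times J$. Consider the operators $W(h)_LW(k)_R$ in a slightly larger member of $\mathcal O$, with $h$ constant on $I$ and $k$ constant on $J$. They commute with $B_0(O)$. They multiply $V_\lambda$ by a character of $\lambda$, and every character occurs.

Their images thus implement a continuous action of the dual group of $\Lambda$ on the weak closure $P$ of $\pi(\sum_\lambda V_\lambda B_0(O))$. Averaging gives a faithful normal expectation from $P$ onto $\pi(B_0(O))$ which extends $E$. Let $\phi$ be a faithful normal state on $B_0(O)$. Then both $P$ and $B_\Lambda(O)$ are the weak closure of $\sum_\lambda V_\lambda B_0(O)$ in the GNS representation of $\phi\circ E$. Hence $\pi$ extends to a normal isomorphism.

So $\pi$ is a boundary representation of type $x$. The vacuum of $H^0$ is cyclic, and by Prop. 3.4(3) it spans the space of invariant vectors. ∎

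## §4. Applications

### 4.1 The compact boson

**Theorem 4.1.** *Conj. 1 is true for every $R>0$. A boundary condition of $B_R$ has compact spectrum unless $R$ is irrational and $|x|<1$. In that case $L_0$ has pure point spectrum, its eigenvalues are dense in $[0,\infty)$, and infinitely many independent eigenvectors have eigenvalue at most $1/4$.*

*Proof.* For $x=\pm1$ we have $\Lambda_x\simeq\mathbb Z$. Th. 3.6 gives two circles, on which the currents are identified up to sign.

For $|x|<1$ we have $\Lambda_x=\Lambda_R\cap\Lambda_1$. If $R$ is irrational, this group is zero. There is then exactly one boundary condition for each $x\in(-1,1)$.

If $R=a/b$, then $\Lambda_x=\{p+\bar p\in a\mathbb Z,\ p-\bar p\in b\mathbb Z\}$, and there is a two-torus of boundary conditions for each $x$. Let us compare this with the description in Conj. 1. The $SO(4)$ orbit of a Cardy condition of $B_1$ is a copy of $SU(2)$. It contains every type and is preserved by all $a_\chi$, so by Th. 3.6 it is all of $\mathrm{Bd}(B_1)$. The condition $|x|<1$ selects the matrices with no zero entry.

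Now apply Th. 3.6 to the common subnet $B_{\Lambda_x}$ of $B_R$ and $B_1$. Over $|x|<1$, restriction from $B_R$ to this subnet is bijective. Restriction from $B_1$ is the quotient by the annihilator of $\Lambda_x$, which is $\mathbb Z_a\times\mathbb Z_b$. This proves Conj. 1.

The statements on the spectrum follow from Th. 3.6(3). For the last one, write (2.1) as
$$
\cos2\pi\delta=\tfrac{1+x}2\cos2\pi(p-\bar p)+\tfrac{1-x}2\cos2\pi(p+\bar p).
$$
For irrational $R$, the pairs $(p+\bar p,p-\bar p)$ are dense modulo $\mathbb Z^2$. So the values of $\delta$ are dense in $[0,1/2]$. ∎

We call the boundary conditions with $R$ irrational and $|x|<1$ the *Friedan–Janik conditions*. By Lemma 2.2 they are irreducible and satisfy clustering. Their trace $\mathrm{Tr}\,q^{L_0}$ diverges. The continuous density of states discussed in [Ja], [GR] and [CRS] is obtained from the boundary state, and is not the spectral measure of $L_0$ in this representation.

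### 4.2 Orbifolds

Let $B$ be $\mathbb Z_2$-graded as in 3.2, with grading automorphism $\kappa$ and even part $B^0$. A boundary condition of $B$ *restricts* to one of $B^0$ on the cyclic subspace of $\Omega$. Let $M^0(K)$ be defined like $M(K)$, using only $B^0$.

We will use the following observation. An even monomial in double cones with hull in $K$ is also a monomial in even elements, in double cones with hull in $K$. To see this, insert factors $\pi(V)^*\pi(V)$, with $V$ an odd unitary, along chains joining the double cones of the monomial.

**Proposition 4.2.** *(1) Restriction induces a bijection $\mathrm{Bd}(B)/\kappa\to\mathrm{Bd}(B^0)$.*

*(2) If $\pi\circ\kappa\not\simeq\pi$, then $M(K)=M^0(K)$ for every $K$.*

*Proof.* Ad (1): Let $\pi^0\in\mathrm{Bd}(B^0)$, and let $\Pi$ be the induced representation on $H^0\oplus(V\otimes H^0)$. If $\pi\in\mathrm{Bd}(B)$ restricts to $\pi^0$, then
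$$
(\xi,V\otimes\zeta)\mapsto\xi+\pi(V)\zeta
$$
is a nonzero intertwiner from $\Pi$ to $\pi$. So $\pi$ is a subrepresentation of $\Pi$.

The commutant $\Pi'$ is graded. Its even part is $\mathbb C$, because $\pi^0$ is irreducible and $H^0$ is cyclic. So its odd part is zero or is spanned by a self-adjoint unitary. Hence $\Pi$ is either irreducible or the sum of two inequivalent irreducible representations exchanged by $\kappa$.

We claim that every invariant vector lies in $\Pi'\Omega$. It suffices to consider an odd invariant unit vector $\Omega'=V\otimes\zeta$. Let $b$ be an even monomial, and dilate it toward a point surrounded by the double cone of $V$. For small $s$, Lemma 3.5 shows that $b_s$ acts on the odd part as $1\otimes b_s$. By Lemma 2.2(2) applied to $\pi^0$,
$$
\langle\Omega',b\Omega'\rangle=\langle\zeta,b_s\zeta\rangle\longrightarrow\omega(b).
$$
Odd monomials have expectation zero in both $\Omega$ and $\Omega'$. So $b\Omega\mapsto b\Omega'$ defines an element of $\Pi'$, which proves the claim.

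It follows that each irreducible summand of $\Pi$ has a unique vacuum and restricts to $\pi^0$. This proves (1).

Ad (2): Since $\omega\circ\kappa\neq\omega$, some odd monomial $b$ has $\omega(b)\ne0$. Dilate $b$ toward a point of $K$. Let $V\in B(O)$ be an odd unitary with $\hat O\subset K$. Then $\pi(V)b_s\in M^0(K)$ for small $s$, and $\pi(V)b_s\to\omega(b)\pi(V)$ weakly. So $\pi(V)\in M^0(K)$. ∎

Let $\theta$ be an involutive automorphism of $B_R$ which reverses both currents. It sends charge $\lambda$ to charge $-\lambda$.

An *orbifold* of $B_R$ is a $\mathbb Z_2$-graded net $B'$ with even part $B_R^\theta$, whose odd sector has monodromy $-1$ with the odd sector of $B_R$. Explicitly, let $O_1,O_2,O_3$ be spacelike separated, with $O_2$ between the other two. If $b_1\in B_R(O_1)$ and $b_3\in B_R(O_3)$ are $\theta$-odd, then $b_1b_3$ anticommutes with the odd elements of $B'(O_2)$.

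**Theorem 4.3.** *Let $B'$ be an orbifold of $B_R$, with grading automorphism $\kappa$.*

*(1) Restriction to the common even part gives a bijection*
$$
\mathrm{Bd}(B')/\kappa\ \simeq\ \mathrm{Bd}(B_R)/\theta .
$$

*(2) Suppose that $\pi'\in\mathrm{Bd}(B')$ is not $\kappa$-invariant. Then a corresponding $\pi\in\mathrm{Bd}(B_R)$ is $\theta$-invariant, and is not a Friedan–Janik condition.*

*Proof.* Part (1) is Prop. 4.2(1) applied twice.

Ad (2): Choose $O_2$ surrounding $G$, and $K\supset\hat O_2$. By Prop. 4.2(2), the image under $\pi'$ of an odd unitary of $B'(O_2)$ belongs to $M^0(K)$ in the common restriction $\pi^0$.

The representation $\pi$ is contained in the one induced from $\pi^0$. By Lemma 3.5, the latter is a multiple of $\pi^0$ on each algebra $M^0(K_1)$. So our unitary defines a unitary $v\in M(K)$ in the representation $\pi$, with the same relations with even elements.

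It commutes with $M^0(G)$, and with $\pi(B_R(O_3))$ for $O_3$ surrounding $K$. The monodromy relation then gives
$$
v\,\pi(b)\,v^*=\pi(\theta(b))\qquad\text{for }b\in B_R(O_1),\ \hat O_1\subset G. \tag{4.1}
$$
Dilate a monomial $b$ toward a point of $G$. By (4.1) and Lemma 2.2(2),
$$
\omega(\theta(b))=\lim_{s\to0}\omega(vb_sv^*)=\omega(b).
$$
So $\pi$ is $\theta$-invariant.

Suppose now that $\pi$ is a Friedan–Janik condition. Then $N=\mathcal F$, and the Hilbert space is $\bigoplus_{\lambda\in\Lambda_R}\pi(V_\lambda)H_N$. Let $P_\lambda$ be the projections onto the summands, and consider the positive operators on $H_N$ given by
$$
y_\lambda=P_0v^*P_\lambda vP_0,\qquad \sum_\lambda y_\lambda=1 .
$$
Take the $V_\lambda$ in a double cone with hull in $K$. The algebra $M(K)$ is the weak closure of $\sum_\lambda\pi(V_\lambda)N(K)$. Hence $\pi(V_\lambda)^*P_\lambda vP_0\in N(K)P_0$, and so $y_\lambda\in\mathcal F(K)$. By (4.1), $v$ normalizes $N(G)$, so $y_\lambda$ commutes with $\mathcal F(G)$.

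Let $A$ and $C$ be the images of unitaries of charge $\mu$, localized in a fixed $O_1$ whose hull has closure in $G$, and in an $O_3$ surrounding $K$, respectively. Then $C^*A$ commutes with every $P_\lambda$, whereas $vC^*Av^*$ has charge $-2\mu$. Since $C$ commutes with $N(K)$, Prop. 3.4(1) gives
$$
y_{\lambda+2\mu}=A^*C\,y_\lambda\,C^*A=\alpha_\gamma^{-1}(y_\lambda), \tag{4.2}
$$
where $\gamma$ is the path of $A$.

By compactness of $SU(2)\times SU(2)$, there are distinct $\mu_k\in\Lambda_R$ for which both end values of this path tend to $1$. Choose loops $\gamma_k$, tending to $1$ in the smooth topology, which agree with the corresponding paths on $K\setminus\hat O_1$.

On $K$, the path and $\gamma_k$ differ by a loop supported in $G$. Such a loop acts trivially on $\mathcal F(G)'$. So (4.2) gives
$$
y_{\lambda+2\mu_k}=\alpha_{\gamma_k}^{-1}(y_\lambda)\longrightarrow y_\lambda\quad\text{weakly}.
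$$
The left side tends weakly to zero, because $\sum_\lambda y_\lambda=1$. Thus every $y_\lambda$ is zero, which is a contradiction. ∎

### 4.3 The Ising model

Let $\kappa$ be the simultaneous spin flip of $\mathcal I\otimes\mathcal I$. It is well known that $\mathcal I\otimes\mathcal I$ is an orbifold of $B_{\sqrt2}$ (cf. [Gi], [OA]).

In terms of nets this is seen as follows. The product of the two left-moving fermion sectors has weight one. Its monodromy is $+1$ with the $\kappa$-even part and $-1$ with the odd part. Adjoining it to the even part gives a net with a left and a right current. By the classification of extensions of Heisenberg nets in [AGT], this is a lattice net, and its spectrum identifies it as $B_{\sqrt2}$. The grading automorphism of this extension reverses both currents.

**Theorem 4.4.** *The defect lines of the Ising model are exactly the following:*

*(1) an open interval obtained from the Dirichlet conditions of $B_{\sqrt2}$, and an open interval obtained from the Neumann conditions;*

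*(2) the eight products of two Cardy conditions which are not both free;*

*(3) one defect line for each Friedan–Janik condition $x\in(-1,1)$.*

*The lines in (1) and (3) are invariant under the spin flip, and those in (3) do not have compact spectrum. In particular, Conj. 2 is true.*

*Proof.* The automorphism $\theta$ preserves the type $x$, and $\theta a_\chi=a_{\chi^{-1}}\theta$. By Th. 3.6 it acts as a reflection on each of the two circles, with two fixed points on each. It fixes every Friedan–Janik condition. So $\mathrm{Bd}(B_{\sqrt2})/\theta$ consists of two closed intervals and one open interval.

By Th. 4.3, there is exactly one defect line over each point of this set, with the possible exception of the four end points. This gives (1) and (3).

The eight products in (2) form four $\kappa$-orbits with two elements each. By Th. 4.3, these orbits lie over distinct end points. They therefore account for all the remaining defect lines.

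Finally, the Hilbert space of a line in (3) contains the $\theta$-even subspace of a Friedan–Janik condition. Since $\theta$ exchanges the summands of $\lambda$ and $-\lambda$, Th. 4.1 gives infinitely many independent vectors of energy at most $1/4$ in this subspace. ∎

### 4.4 More examples

An interface between $B_R$ and $B_{R'}$ is *topological* if the left and right stress tensors both pass through it unchanged. Such interfaces were studied in [FGRS]. After folding, a topological interface with a unique vacuum is a boundary condition with $r=2$ for the lattice
$$
\Lambda=\{((p,\bar p'),(p',\bar p)):\ (p,\bar p)\in\Lambda_R,\ (p',\bar p')\in\Lambda_{R'}\}.
$$
Th. 3.6 gives the following.

**Corollary 4.5.** *For any $R,R'>0$, the topological interfaces between $B_R$ and $B_{R'}$ with a unique vacuum are classified by a point $x\in[-1,1]^2$, together with a point in a principal homogeneous space for the dual group of*
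$$
\Lambda_x=\{((p,\bar p),(p',\bar p'))\in\Lambda_R\times\Lambda_{R'}:\ (p,p')\in\Gamma_{x_1},\ (\bar p',\bar p)\in\Gamma_{x_2}\}.
$$

For $R=R'=1$ and $x$ in the interior of the square, $\Lambda_x$ has rank four. This gives the six parameters of $SO(4)$, in agreement with [CLR].

For $R=R'$ with $R^2$ irrational, the corners $(1,1)$ and $(-1,-1)$ each carry a two-torus, and together these form the symmetry group $U(1)^2\rtimes\mathbb Z_2$. The other two corners, and each interior point of the square, carry exactly one interface.
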